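\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
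\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\title[Small $K$ types and the fundamental principle]{Small $K$ types and the fundamental principle on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite center, not necessarily linear, and let $K$ be a maximal compact subgroup. The $K$ finite tempered distributions on $G$ are shown to form an injective $(\g,K)$ module. Hence an arbitrary invariant system of differential equations between homogeneous vector bundles on $G/K$ is solvable in sections of moderate growth whenever the right hand side satisfies the compatibility conditions. Every tempered solution of the homogeneous system is shown to be a Poisson integral of a solution of a system with constant coefficients. These results give the fundamental principle of Ehrenpreis, Malgrange and Palamodov on $G/K$ in the class of moderate growth, and they extend the exactness of the Casselman--Wallach functor to all finitely generated $(\g,K)$ modules. The proof is a reduction to principal series admitting a small $K$ type. For linear groups of real rank one, solvability is also proved with no growth condition.
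\end{abstract}

\maketitle

\section{Introduction}

For a semisimple Lie group $G$ with a maximal compact subgroup $K$, much of the analysis on $G/K$ rests on the polynomial matrices $P^\gamma$ of Kostant [Kos]. They compare a spherical principal series with the module generated freely by its spherical vector. They enter Helgason's proof that a nonzero invariant differential operator on $G/K$ is surjective on smooth functions [He], and they decide when the Poisson transform is injective. Wallach introduced small $K$ types in order to have such matrices for nonlinear groups as well, and used them to prove the Casselman--Wallach theorem [RRG II]. For split groups of type other than $C_n$, Lee computed the determinants of the resulting matrices $P^\xi$ [Lee].

These theorems concern either one scalar operator or a module of finite length. On Euclidean space no such restriction is needed. By the fundamental principle of Ehrenpreis, Malgrange and Palamodov [Ehr], every system with constant coefficients is solvable under its compatibility conditions, and the solutions of the homogeneous system are integrals of exponential solutions. Olbrich and Palmirotta [OP] conjectured the solvability statement for invariant systems on $G/K$ in the class of all smooth sections, and proved it for the hyperbolic plane. In this article we prove solvability and an integral representation, for every $G$ and every invariant system, in the class of moderate growth.

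Let $G$ be a connected semisimple Lie group with finite center, and let $\g=\fk\oplus\fp$ be the complexified Cartan decomposition. Let $\|g\|=e^{d(K,gK)}$, where $d$ is the distance on $G/K$. Denote by $L$ and $R$ the left and right regular actions. Let $\cS(G)$ be the space of smooth functions all of whose derivatives decay faster than every power of $\|g\|$. The elements of the dual $\cS'(G)$ are called \emph{tempered}. They are the finite sums of derivatives of continuous functions bounded by a power of $\|g\|$, so the class is much larger than Harish-Chandra's. A smooth function $f$ has \emph{moderate growth} if there is an $r$ such that $L(u)f=O(\|g\|^r)$ for all $u\in U(\g)$. Let $\cA$ be the $(\g,K)$ module of $K$ finite vectors of $\cS'(G)$ under $R$. No finiteness is imposed on the left.

For a finite dimensional $K$ module $E$, let $Y(E)=U(\g)\otimes_{U(\fk)}E$. Then $\Hom_{(\g,K)}(Y(E),\cA)$ is the space of tempered sections of $G\times_KE^*$. An invariant differential operator $D$ from $G\times_KE_0^*$ to $G\times_KE_1^*$ is the same as a $(\g,K)$ map $Y(E_1)\to Y(E_0)$. As $U(\g)$ is Noetherian, this map extends to an exact sequence
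\begin{equation}\label{pres}
Y(E_2)\to Y(E_1)\to Y(E_0)\to V\to0 .
\end{equation}
The first arrow defines the \emph{compatibility operator} $D_1$, through which every invariant operator that kills the image of $D$ factors. The solutions of $Df=0$ form the space $\Hom_{(\g,K)}(V,\cA)$. Every finitely generated $(\g,K)$ module $V$ arises in this way, and in general it is not admissible. The first main result is the following.

\medskip
\noindent\textbf{Theorem 1.} \emph{Let $G$ be a connected semisimple Lie group with finite center.}
\begin{enumerate}
\item \emph{$\Ext^i_{(\g,K)}(V,\cA)=0$ for every finitely generated $(\g,K)$ module $V$ and every $i>0$.}
\item \emph{Let $D$ be an invariant differential operator between homogeneous vector bundles on $G/K$, and let $h$ be a tempered section. The equation $Df=h$ has a tempered solution if and only if $D_1h=0$. If $h$ is smooth of moderate growth, then $f$ can be chosen smooth of moderate growth.}
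\end{enumerate}
\medskip

Let $P=MAN$ be a minimal parabolic subgroup with complexified Lie algebra $\fq=\mathfrak m+\fa+\fn$, and let $\rho$ be half the sum of the roots of $\fa$ in $\fn$. The second main result describes all tempered solutions.

\medskip
\noindent\textbf{Theorem 2.} \emph{Let $V$ be a finitely generated $(\g,K)$ module. For every $u\in\Hom_{(\g,K)}(V,\cA)$ there exist $j\geq1$ and}
\[
\psi\in\Hom_{(\fq,M)}\big((V/\fn^jV)\otimes\C_{-2\rho},\,\cS'(G)\big)
\]
\emph{such that}
\[
u(v)=\int_KR(k)\,\psi(k^{-1}v)\,dk\qquad(v\in V).
\]
\emph{Conversely, every such integral lies in $\Hom_{(\g,K)}(V,\cA)$.}
\medskip

Here $\psi$ is determined by its restriction to $KA$. The restriction is an arbitrary $M$ equivariant tempered solution of the constant coefficient system on $A$ defined by the $U(\fa)$ module $V/\fn^jV$, with $K$ as a parameter. Thus Theorem 2 extends to all invariant systems the representation of joint eigenfunctions of moderate growth as Poisson integrals of distributions [OSe].

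Let $Y(E)^\infty$ be the space of Schwartz sections of $G\times_KE$. For $V$ as in \eqref{pres}, let $V^\infty$ be the cokernel of $Y(E_1)^\infty\to Y(E_0)^\infty$. It does not depend on the presentation.

\medskip
\noindent\textbf{Theorem 3.} \emph{For every finitely generated $(\g,K)$ module $V$, the space $V^\infty$ is Hausdorff, hence a smooth Fr\'echet representation of moderate growth. The functor $V\mapsto V^\infty$ is exact and faithful, and it takes every morphism to a map with closed range. On modules of finite length it is the Casselman--Wallach functor.}
\medskip

In real rank one the growth condition can be dropped, which proves the conjecture of [OP] in this case.

\medskip
\noindent\textbf{Theorem 4.} \emph{Let $G$ be linear of real rank one, and let $h$ be any smooth section. Then $Df=h$ has a smooth solution if and only if $D_1h=0$.}
\medskip

We do not settle the conjecture for sections of unrestricted growth in higher rank. The following table lists the solvability results.

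\medskip
\noindent\textbf{Summary}
\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
System & Sections & $G$ & Reference\\ \hline
One scalar operator & Smooth & Any & [He]\\ \hline
$V$ of finite length & Smooth & Linear & [KS], [Kas]\\ \hline
Any & Smooth & $SL(2,\R)$ & [OP]\\ \hline
Any & Smooth & Linear, rank one & Theorem 4\\ \hline
Any & Moderate growth & Any & Theorem 1\\ \hline
\end{tabular}
\end{center}
\medskip

For the proof of Theorem 1 we localize $\Ext^i(V,\cA)$ at a maximal ideal of the center $Z(\g)$ of $U(\g)$. This allows us to discard any polynomial factor that does not vanish at a given parameter. Every $V$ is filtered by submodules of families of principal series. We resolve these families by tensor products of finite dimensional modules with very dominant families admitting a small $K$ type. There the matrices $P^\xi$ are invertible, so the families are locally projective. It remains to compare their solutions with distributions on $G/MN$. For this we invert the Fourier transform up to a polynomial factor, by a limit of waves that involves no expansion in $K$ types.

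Modules of finite length are studied from this point of view in [BK], [BO], [Cas], [KS] and Chapter 11 of [RRG II], and holomorphic families of them in [BK]. A version of the fundamental principle for $K$ finite solutions is given in [OSW]. Several ingredients of our proof have a history. Passing from a small $K$ type to all principal series by tensor products is Wallach's idea. Descending induction through the subrepresentation theorem is used for finite length in [HT]. The wave equation of section 4 is that of Semenov-Tian-Shansky [STS], and obtaining decay from finite propagation follows Anker [An]. For the trivial $K$ type, Theorem \ref{inversion} is close to Eguchi's description of the Fourier transforms of the $L^p$ Schwartz spaces [Eg].

The article is laid out as follows. In section 2, we recall small $K$ types and the matrices $P^\xi$. In section 3, we derive structural results on finitely generated modules and on the Poisson transform. In section 4, we prove the inversion formula. In section 5, we prove Theorem 1(1) and Theorem 2. In section 6, we derive the remaining statements.

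\section{Small $K$ types and the $P^\xi$ Matrix}

Let $G_\C$ be the simply connected group with Lie algebra $\g$, and let $G_\R$ be its connected subgroup with Lie algebra $Lie(G)$. If $\widetilde G$ is a finite cover of $G$, then $\cS'(G)$ is the direct summand of $\cS'(\widetilde G)$ on which the covering group acts trivially. We may therefore assume that $G$ covers $G_\R$. Denote by $\Gamma\subset M$ the kernel of $G\to G_\R$. In this section, we fix notation for principal series and recall the facts on small $K$ types that are needed.

Let $\cO=S(\fa)$ be the algebra of polynomials in $\nu\in\fa^*$. The Weyl group $W$ acts by $w\cdot\nu=w(\nu-\rho)+\rho$, and $\cO^W$ denotes the invariants for this action. By a \emph{$P$ module} we mean a $(\fq,M)$ module that is finitely generated over $U(\fa)$ and killed by a power of $\fn$. An $\cO$ module is given the action of $\fa$ in which $H$ acts as the function $\nu(H)$, with $M$ and $\fn$ acting trivially.

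For a $P$ module $E$, let $I(E)$ be the space of $K$ finite functions $F:K\to E$ with $F(km)=m^{-1}F(k)$. The group $K$ acts by left translation, and $X\in\g$ acts by
\[
(XF)(k)=-(R(X')F)(k)+X''F(k),
\]
where $\Ad(k^{-1})X=X'+X''$ with $X'\in\fk$ and $X''\in\fa+\fn$. The functor $I$ is exact. For an irreducible $M$ module $\sigma$, $I_{\sigma,\nu}=I(\sigma\otimes\C_\nu)$ is the principal series without $\rho$ shift. Its elements extend to $G$ by $F(gman)=a^{-\nu}\sigma(m)^{-1}F(g)$, and we write $\pi_\nu$ for the action of $G$. Integration over $K$ pairs $I_{\sigma,\nu}$ invariantly with $I_{\sigma^*,2\rho-\nu}$.

A $K$ type $(\tau,V_\tau)$ is \emph{small} if $\sigma=\tau|_M$ is irreducible.

\begin{theorem}[11.3 and 11.A.2 of {[RRG II]}; see also {[OSh]}]\label{wallach}
Every character of $\Gamma$ is the central character of a small $K$ type. Let $\tau$ be small, and let $\mathbb D=\End_{(\g,K)}(Y(V_\tau))$.
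\begin{enumerate}
\item The action on the $\tau$ component of $I_{\sigma,\nu}$ defines an isomorphism $\mathbb D\cong\cO^W$.
\item Each $K$ isotypic component of $Y(V_\tau)$ is free over $\mathbb D$, of rank equal to the dimension of the same component of $I_{\sigma,\nu}$.
\end{enumerate}
\end{theorem}

Fix a small $K$ type $\tau$ and a basis $h_1,\dots,h_n$ of $\cO$ over $\cO^W$. Let
\[
\cY=Y(V_\tau)\otimes_{\mathbb D}\cO=\bigoplus_iY(V_\tau)\otimes h_i .
\]
This is a finitely generated projective $(\g,K)$ module with a commuting action of $\cO$. Let $\iota:\cY\to I(\sigma\otimes\cO)$ be the $\cO$ linear $(\g,K)$ map with $\iota(v)(k)=\tau(k^{-1})v$ for $v\in V_\tau$, and let $\iota_\nu$ be its specialization at $\nu$. On a $K$ type $\xi$, the map $\iota$ is given by a square matrix over $\cO$. This is the matrix $P^\xi$ of [Kos] and [Lee].

Let $\bar N$ be opposite to $N$. For $\re(\nu-\rho)$ strictly dominant, let $J_\nu F=\int_{\bar N}F(\bar n)\,d\bar n$. The map $J_\nu$ kills $\bar\fn I_{\sigma,\nu}$ and has $\fa$ weight $\nu-2\rho$. By Schur's Lemma, $J_\nu\iota_\nu(v)=c(\nu)v$ for a scalar $c(\nu)$. By the determinant formula for intertwining operators [VW], a positive power of $c$ is a nonzero constant times a finite product
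\begin{equation}\label{gamma}
\prod_j\frac{\Gamma(\ell_j(\nu)+a_j)}{\Gamma(\ell_j(\nu)+b_j)},
\end{equation}
where each $\ell_j$ is a positive multiple of $(\nu,\alpha)$ for a positive root $\alpha$.

Fix a real, strictly dominant $H\in\fa$ and let $a_t=\exp(tH)$. Suppose $\re(\nu-2\rho)$ is strictly dominant, and let $F$, $F'$ be smooth vectors of $I_{\sigma,\nu}$, $I_{\sigma^*,2\rho-\nu}$. With the usual normalization of $d\bar n$,
\begin{equation}\label{limit}
\lim_{t\to\infty}e^{t(2\rho-\nu)(H)}\langle\pi_\nu(a_t)F,F'\rangle=\langle J_\nu F,F'(e)\rangle .
\end{equation}
This is Langlands' limit formula. The expression on the left equals $\int_{\bar N}\langle F(\bar n),F'(a_t\bar na_t^{-1})\rangle d\bar n$, and dominated convergence applies.

\begin{defn}
$\nu_0$ is \emph{very dominant} if $\re(\nu_0-2\rho)$ is strictly dominant and no gamma function in \eqref{gamma} has a pole at $\nu_0$.
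\end{defn}

For any $\nu_0$, the parameter $\nu_0+4j\rho$ is very dominant for all large $j$.

\begin{lemma}\label{cyclic}
If $\nu_0$ is very dominant, then $\det P^\xi(\nu_0)\neq0$ for all $\xi$. Hence $\iota$ is injective, and it is bijective after localization at $\nu_0$.
\end{lemma}

\begin{proof}
Let $F'\in I_{\sigma^*,2\rho-\nu_0}$ annihilate the image of $\iota_{\nu_0}$. By analyticity it annihilates $\pi_{\nu_0}(g)\iota_{\nu_0}(v)$ for all $g$ and $v$. Applying \eqref{limit} to the translates of $F'$ gives $c(\nu_0)\langle v,F'(g)\rangle=0$. As $c(\nu_0)\ne0$, $F'=0$. So $\iota_{\nu_0}$ is surjective, and the matrices are square.
\end{proof}

The determinant formulas of [Kos] and [Lee] give the exact region of invertibility in the cases they cover. Lemma \ref{cyclic} is enough for us and holds for all $G$.

\section{Structural Results}

In 3.1, we filter a finitely generated module by submodules of induced modules. In 3.2, we treat systems with constant coefficients and define the Poisson transform. In 3.3, we define localized $\Ext$ groups.

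\subsection{}
We use three standard facts [RRG I, Chapters 3 and 4]. Each $K$ isotypic component $V(\xi)$ of a finitely generated $(\g,K)$ module $V$ is finitely generated over $Z(\g)$. If $V$ also has an infinitesimal character, it has finite length. If $V$ is nonzero of finite length, then $V\neq\fn V$ (Casselman).

For $V$ finitely generated, $V/\fn^jV$ is a $P$ module, since $\g=\fn+\fa+\fk$. Sending $v$ to the function $k\mapsto k^{-1}v+\fn V$ defines a $(\g,K)$ map $V\to I(V/\fn V)$, whose kernel lies in $\fn V$.

\begin{lemma}\label{filtration}
A finitely generated $(\g,K)$ module $V$ has a finite filtration such that, for each successive quotient $U$, the map $U\to I(U/\fn U)$ is injective.
\end{lemma}

\begin{proof}
As $V$ is Noetherian, it suffices to find one such nonzero submodule $U$ when $V\ne0$. Let $\mathfrak r\subset Z(\g)$ be maximal among the annihilators of nonzero vectors. It is prime, and the vectors it kills form a nonzero submodule $V_1$ that is torsion free over $B=Z(\g)/\mathfrak r$.

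We assert that $V_1$ has a nonzero submodule $U$ such that $U/U'$ is $B$ torsion for every nonzero submodule $U'\subset U$. Otherwise there is an infinite chain $U_1\supset U_2\supset\cdots$ in which no quotient is torsion. The $B$ modules $U_j(\xi)/U_{j+1}(\xi)$ are finitely generated and countable in number. As $\C$ is uncountable, they are all free at some maximal ideal $\chi$ of $B$. Then the images of the $U_j$ in $U_1/\chi U_1$ decrease strictly. This is impossible, since $U_1/\chi U_1$ has finite length.

Suppose that the kernel of $U\to I(U/\fn U)$ is nonzero. Then $bU\subset\fn U$ for some nonzero $b\in B$. Let $\chi$ be a maximal ideal not containing $b$. The module $\bar U=U/\chi U$ is nonzero, because the $U(\xi)$ are finitely generated and torsion free. It has finite length and $\bar U=\fn\bar U$, a contradiction.
\end{proof}

\subsection{}
Let $\cS'(K\times A)$ be the space of finite sums of derivatives of continuous functions on $K\times A$ that are bounded by a power of $\|a\|$. The algebra $\cO$ acts by constant coefficient operators on $A$. We use Malgrange's theorem [Mal]: the tempered distributions on $\R^m$, in the sense of Schwartz, form an injective module over the ring of polynomials.

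\begin{lemma}\label{euclid}
$\cS'(K\times A)$ is an injective $\cO$ module.
\end{lemma}

\begin{proof}
Identify $A$ with $\R^\ell$, with coordinates $x_i$. For $0\le j\le\ell$, let $\cD_j$ be the space of distributions on $K\times\R^\ell_x\times\R^j_s$ whose support is bounded in $s$, and which become tempered in the sense of Schwartz after division by some power of $\prod_{i>j}\cosh x_i$. Let the $i$th generator of $\cO$ act by $\partial_{x_i}+s_i$ for $i\le j$, and by $\partial_{x_i}$ for $i>j$. Then $\cD_0=\cS'(K\times A)$.

We first show that $\cD_\ell$ is injective. After a Fourier transform in $x$, the generators act by multiplication by $s_i+\sqrt{-1}\,y_i$. The ring of all polynomials is free over the subring they generate. So Malgrange's theorem and a partition of unity on $K$ show that the module is injective if the condition on the support is dropped. A map from an ideal of $\cO$ to $\cD_\ell$ thus extends to $\cO$ with values in the larger module. Multiplying the extension by a cutoff function of $s$ gives an extension with values in $\cD_\ell$.

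Now consider the sequence of $\cO$ modules
\[
0\to\cD_j\xrightarrow{\ \partial_{s_j}+x_j\ }\cD_j\to\cD_{j-1}\to0,
\]
in which the last map is $T\mapsto\int e^{s_jx_j}T\,ds_j$. We assert that it is exact. The first map is injective by the condition on the support. Write an element of $\cD_{j-1}$ as $u_++u_-$, with supports in $x_j\geq-1$ and $x_j\le1$. For large $r$ it is the image of $\delta(s_j-r)e^{-rx_j}u_++\delta(s_j+r)e^{rx_j}u_-$. If $T$ is in the kernel of the last map, then
\[
T'=\int_{-\infty}^{s_j}e^{(s-s_j)x_j}T\,ds=-\int_{s_j}^\infty e^{(s-s_j)x_j}T\,ds
\]
has bounded support in $s_j$ and satisfies $(\partial_{s_j}+x_j)T'=T$. The first formula shows that $T'$ is tempered in $x_j$ for $x_j\geq-1$, and the second for $x_j\le1$. This proves exactness. If $\cD_j$ is injective, the sequence splits and $\cD_{j-1}$ is injective.
\end{proof}

For a $P$ module $E$, let
\[
\cB(E)=\Hom_{(\fq,M)}(E\otimes\C_{-2\rho},\cS'(G)).
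\]

\begin{lemma}\label{Bexact}
The functor $\cB$ is exact.
\end{lemma}

\begin{proof}
The action of $\fn$ on $E$ exponentiates to a polynomial action of $N$. An $\fn$ equivariant map $\psi:E\to\cS'(G)$ has the form $\psi(e)(kan)=\psi_0(ne)(k,a)$ for a unique linear map $\psi_0:E\to\cS'(K\times A)$, and every $\psi_0$ occurs. Hence $\cB(E)=\Hom_{(\fa,M)}(E\otimes\C_{-2\rho},\cS'(K\times A))$. This is exact in $E$ by Lemma \ref{euclid} and the compactness of $M$.
\end{proof}

Define the Poisson transform $\cP:\cB(E)\to\Hom_{(\g,K)}(I(E),\cA)$ by
\[
(\cP\psi)(F)=\int_KR(k)\psi(F(k))\,dk .
\]
The factor $\C_{-2\rho}$ makes the integrand a density on $G/P$, and integration by parts gives the equivariance under $\g$. The map $\cP$ is natural in $E$.

\subsection{}
The modules $I(E)$ are usually not finitely generated, so we localize. Let $\mathcal Z$ be $Z(\g)$ or $\cO$, and let $y$ be a maximal ideal of $\mathcal Z$. Consider $(\g,K)$ modules $X$ with a commuting action of $\mathcal Z$, which is the natural one if $\mathcal Z=Z(\g)$.

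\begin{defn}
A \emph{lattice} of $X$ at $y$ is a $\mathcal Z$ stable submodule $X'$, finitely generated over $U(\g)$, such that $(X/X')_y=0$. If there is one, we say that $X$ is \emph{finite at $y$} and set
\[
\cE^i_y(X)=\Ext^i_{(\g,K)}(X',\cA)_y .
\]
\end{defn}

The sum of two lattices is a lattice, and the quotient of two nested lattices is killed by a single element outside $y$. Hence $\cE^i_y(X)$ does not depend on $X'$. A lattice of $X$ induces lattices of its $\mathcal Z$ stable submodules and quotients. So these are finite at $y$, and short exact sequences give long exact sequences. The relative Lie algebra complex shows that $\cE^i_y=0$ for $i>\dim\fp$.

\section{Inversion Formula for the Fourier Transform}

Let $\tau$, $\sigma$ and $\cY$ be as in section 2. In this section, we show that the Poisson transform for $\cY$ is bijective after localization at a very dominant point. In 4.1, we define the Fourier transform. In 4.2, we construct the wave group. In 4.3, we prove the inversion formula.

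\subsection{}
Let $\cT=\cY^\infty$, the space of $n$-tuples of Schwartz sections of $G\times_KV_\tau$. Its dual is $\Hom_{(\g,K)}(\cY,\cA)$, and $\cO$ acts on it by matrices with entries in $\mathbb D$. Make $\cS(G)$ a right module by $\varphi\cdot g=R(g^{-1})\varphi$ and $\varphi\cdot X=-R(X)\varphi$. Each $\varphi\in\cS(G)$ and $y\in\cY$ define an element $\varphi\otimes y$ of $\cT$, and $(\varphi\cdot u)\otimes y=\varphi\otimes uy$ for $u\in U(\g)$. The topology of $\cT$ is given by the norms
\[
\|f\|_{r,m}^2=\sum_u\int_G\|g\|^{2r}\,|L(u)f(g)|^2\,dg ,
\]
where $u$ runs over a basis of the elements of $U(\g)$ of degree at most $m$. Let $\cT_{r,m}$ be the completion of $\cT$ in this norm. It is a space of square integrable sections.

Let $\cH$ be the space of holomorphic maps $\Phi$ from $\fa^*$ to the smooth sections of $K\times_M\sigma$ for which all the seminorms
\[
p_{s,l}(\Phi)=\sup_{|\re\nu|\le s}(1+|\nu|)^l\,\|\Phi(\nu)\|_{C^l(K)}
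\]
are finite. Define the Fourier transform by $\cF(\varphi\otimes y)(\nu)=\pi_\nu(\varphi)\iota_\nu(y)$. It is $\cO$ linear. For given $s$ and $l$,
\begin{equation}\label{Fbound}
p_{s,l}(\cF f)\le C\|f\|_{r,m}\qquad\text{for all large $r$ and $m$.}
\end{equation}
Indeed, $\pi_\nu(g)\iota_\nu(v)$ is bounded by a fixed power of $\|g\|$ for $|\re\nu|\le s$. Derivatives along $K$ can be moved onto $f$, and the Casimir operator gives the decay in $\nu$. In particular $\cF$ extends to $\cT_{r,m}$, with values in holomorphic maps on a tube that grows with $r$.

Define $\cR:\cS(G)\otimes V_\tau\to\cH$ by
\[
\cR(\varphi\otimes v)(\nu)(k)=\int_{M\times A\times N}\varphi(kman)\,a^\nu\sigma(m)v\,dm\,da\,dn .
\]
For $F'\in I_{\sigma^*,2\rho-\nu}$, the Iwasawa integration formula gives
\begin{equation}\label{radon}
\langle\cR(\varphi\otimes v)(\nu),F'\rangle=\int_G\varphi(g)\langle v,F'(g)\rangle\,dg .
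\end{equation}
The map $\cR$ has a continuous linear section $S$: take the inverse Laplace transform on $A$ and multiply by a fixed test function on $N$ of integral one. The transpose of $\cR$ identifies $\cH'$ with $\cB(\sigma\otimes\cO)$ as an $\cO$ module. As $\pi_\nu(\varphi)F=\int_K\cR((\varphi\cdot k)\otimes F(k))(\nu)\,dk$, this identification gives
\begin{equation}\label{transpose}
(\cP\psi)\circ\iota=\psi\circ\cF .
\end{equation}

We use Harish-Chandra's Plancherel theorem in the following form. The representations that occur in $L^2(G)$ and contain $\tau$ belong to finitely many series induced unitarily from discrete series, so their infinitesimal characters have bounded real part. By the subquotient theorem, there is an $s_0>|\rho|$ such that each of them is a subquotient of some $I_{\sigma,\nu}$ with $|\re\nu|\le s_0$.

\begin{lemma}\label{inj}
For large $r$ and $m$, $\cF$ is injective on $\cT_{r,m}$.
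\end{lemma}

\begin{proof}
Take $r$ and $m$ so that $\cF$ is defined for $|\re\nu|\le s_0$. Let $f=\sum f_i\otimes h_i$ and $\hat f_i=\cF(f_i\otimes1)$, and suppose $\sum h_i\hat f_i=0$. By Lemma \ref{cyclic}, for almost every $\nu$ with $\re\nu=\rho$ all the $\iota_{w\cdot\nu}$ are bijective. Then all the $I_{\sigma,w\cdot\nu}$ are isomorphic to $Y(V_\tau)\otimes_{\mathbb D}\C_\nu$, and so they have the same $K$ finite matrix coefficients. Hence $\sum_ih_i(w\cdot\nu)\hat f_i(\nu)=0$ for all $w$. The matrix $(h_i(w\cdot\nu))$ is generically invertible, so $\hat f_i=0$ on the whole tube. The Plancherel theorem gives $f_i=0$.
\end{proof}

\subsection{}
A smooth, compactly supported $\tau$ spherical kernel acts by right convolution on sections of $G\times_KV_\tau$. It multiplies Fourier transforms by its spherical transform. We need the following consequence of Arthur's Paley--Wiener theorem [Art, Theorem III.4.1].

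\medskip
\noindent(PW) \emph{A $W$ invariant entire function that is $O((1+|\nu|)^{-l}e^{d|\re\nu|})$ for all $l$ is the spherical transform of a smooth kernel supported in the ball of radius $d$.}
\medskip

Arthur's theorem requires the function to satisfy those linear relations among finitely many derivatives that the $\tau$ spherical function $\nu\mapsto\phi_\nu(g)$ satisfies for all $g$. By Theorem \ref{wallach}(1), differentiating at $g=e$ shows that these relations hold for every element of $\cO^W$. Hence they hold for every invariant entire function.

\begin{lemma}\label{wave}
There are continuous operators $U(t)$ on $\cT$, for $t\in\R$, that commute with $L$ and satisfy
\[
\cF U(t)f=e^{t\nu(H)}\cF f,\qquad\frac d{dt}U(t)f=U(t)\,\nu(H)f .
\]
There are constants $C_0$ and $m_0$ such that, for all $r,m\geq0$,
\[
\|U(t)f\|_{r,m}\le C_{r,m}\,e^{(r+C_0)|tH|}\,\|f\|_{r+1,m+m_0} .
\]
\end{lemma}

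\begin{proof}
Write $e^{t\nu(H)}h_i=\sum_j\mu_{ij}(t,\nu)h_j$, with $\mu_{ij}$ entire and $W$ invariant in $\nu$. Evaluate at all the points $w\cdot\nu$ and apply Cramer's rule. Division by a fixed nonzero polynomial changes a bound for an entire function only by a constant and by a supremum over a ball of radius one. Hence
\[
|\mu_{ij}(t,\nu)|\le C(1+|\nu|)^{l_0}e^{|tH|(|\re\nu|+C)},
\]
and each derivative in $t$ obeys a similar bound.

Let $\eta$ be a function as in (PW) with $\eta(\rho)=1$, and let $\eta_\epsilon(\nu)=\eta(\rho+\epsilon(\nu-\rho))$. By (PW), $\mu_{ij}\eta_\epsilon$ is the transform of a kernel supported in the ball of radius $|tH|+O(\epsilon)$. On the support of the Plancherel measure, $\re\nu$ is bounded and $|\nu|^2$ is controlled by the Casimir eigenvalue. So for $f$ smooth with compact support, the convolutions converge in $L^2$ with all left derivatives as $\epsilon\to0$. The limits define $U(t)f$. Its support lies within distance $|tH|$ of that of $f$, and
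\[
\|U(t)f\|_{0,0}\le Ce^{C_0|tH|}\|f\|_{0,m_0}.
\]
Decompose $f$ by a partition of unity subordinate to the shells $j-1\le\log\|g\|\le j+1$, with bounded left derivatives. Summing over the shells gives the stated bound for $m=0$. The general case follows because $U(t)$ commutes with $L$. The same estimates applied to the derivatives of $\mu_{ij}$ in $t$ give the differential equation.
\end{proof}

\subsection{}
Let $\lambda_w=(w\cdot\nu-2\rho)(H)\in\cO$. In the next lemma $H$ acts on $\cY$ as an element of $\g$, and $\lambda_w$ acts as an element of $\cO$.

\begin{lemma}\label{eigen}
Let $\nu_0$ be very dominant and let $j\geq1$. There are a linear map $y:V_\tau\to\cY$ and $b_1\in\cO$ with $b_1(\nu_0)\ne0$ such that
\[
(H-\lambda_1)y(v)\in\bar\fn^j\cY,\qquad J_\nu\iota_\nu(y(v))=b_1(\nu)c(\nu)v .
\]
\end{lemma}

\begin{proof}
The quotient $Y(V_\tau)/\bar\fn Y(V_\tau)$ is $U(\fa)\otimes V_\tau$. An element of $\mathbb D$ commutes with $\fa$ and $M$, so it acts on this quotient by an element of $U(\fa)$. Apply $J_\nu\iota_\nu$, which has weight $\nu-2\rho$. We find that $p\in\cO^W\cong\mathbb D$ acts by the polynomial $\mu\mapsto p(\mu+2\rho)$. The coefficients of $\prod_w(X-\lambda_w)$ lie in $\cO^W$. It follows that $\prod_w(H-\lambda_w)$ kills $\cY/\bar\fn\cY$.

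The module $\bar\fn^i\cY/\bar\fn^{i+1}\cY$ is a quotient of $\bar\fn^{\otimes i}\otimes\cY/\bar\fn\cY$. Hence $\cY/\bar\fn^j\cY$ is killed by $\Pi(H)$, where
\[
\Pi(X)=\prod_{i=0}^{j-1}\ \prod_\beta\ \prod_{w\in W}(X-\lambda_w+\beta(H))
\]
and $\beta$ runs over the distinct sums of $i$ positive roots. Write $\Pi(X)=(X-\lambda_1)\Pi_1(X)$, and set $y(v)=\Pi_1(H)v$ and $b_1=\Pi_1(\lambda_1)$. Both formulas are then clear. Each factor of $b_1$ is $(\nu-w\cdot\nu+\beta)(H)$ with $(w,\beta)\ne(1,0)$. It has positive real part at $\nu_0$, because $\re(\nu_0-\rho)$ is strictly dominant.
\end{proof}

\begin{theorem}\label{inversion}
Let $\nu_0$ be very dominant, and let $r$ and $m$ be large. There are $b\in\cO$ with $b(\nu_0)\neq0$ and a continuous linear map $\cG:\cH\to\cT_{r,m}$ such that
\[
\cF\cG\Phi=b\Phi\quad(\Phi\in\cH),\qquad\cG\cF f=bf\quad(f\in\cT).
\]
\end{theorem}

\begin{proof}
Take $r$ and $m$ so that Lemma \ref{inj} holds, and so that the tube on which $\cF$ is defined contains a nonempty open set $\Omega$ where $\re(\nu-2\rho)$ is strictly dominant. Let $\epsilon>0$ be the least value of a positive root on $H$. Choose $j$ with
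\[
j\epsilon>2\rho(H)+(2r+C_0+1)|H|,
\]
and let $y$ and $b_1$ be as in Lemma \ref{eigen}. For $\varphi\in\cS(G)$, $v\in V_\tau$ and $t\geq0$, set
\[
f_t=e^{2t\rho(H)}\,U(-t)\big((\varphi\cdot a_t)\otimes y(v)\big).
\]
By Lemma \ref{wave},
\[
\frac{df_t}{dt}=e^{2t\rho(H)}\,U(-t)\big((\varphi\cdot a_t)\otimes(H-\lambda_1)y(v)\big).
\]
Since $\g=\bar\fn+\fa+\fk$, the element $(H-\lambda_1)y(v)$ is a finite sum of terms $u(v'\otimes h_i)$. Here $v'\in V_\tau$, and $u\in\bar\fn^jU(\bar\fn+\fa)$ has $\fa$ weight $-\beta$ with $\beta(H)\geq j\epsilon$. For such a term,
\[
(\varphi\cdot a_t)\otimes u(v'\otimes h_i)=e^{-t\beta(H)}\,\big((\varphi\cdot u)\cdot a_t\big)\otimes(v'\otimes h_i).
\]
Right translation by $a_t$ commutes with $L$, so it multiplies the norm $\|\cdot\|_{r+1,m+m_0}$ by at most $e^{(r+1)t|H|}$. By Lemma \ref{wave} and the choice of $j$, there are $\delta>0$ and a continuous seminorm $q$ on $\cS(G)$ with
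\[
\|df_t/dt\|_{r,m}\le e^{-\delta t}q(\varphi)|v| .
\]
Hence $\cG_1(\varphi\otimes v)=\lim_{t\to\infty}f_t$ exists in $\cT_{r,m}$ and is continuous in $\varphi$.

For $\nu\in\Omega$ we have $\cF f_t(\nu)=e^{t(2\rho-\nu)(H)}\pi_\nu(\varphi)\pi_\nu(a_t)\iota_\nu(y(v))$. Pair this with $F'\in I_{\sigma^*,2\rho-\nu}$ and move $\pi_\nu(\varphi)$ onto $F'$. The resulting smooth vector has the value $\int\varphi(g)F'(g)dg$ at $e$. So \eqref{limit}, \eqref{radon} and Lemma \ref{eigen} give
\[
\cF\cG_1=b_1c\,\cR\qquad\text{on }\Omega .
\]

The map $\cG_1S:\cH\to\cT_{r,m}$ is bounded by a single seminorm $p_{s,l}$, and we may assume $|\re\nu|<s$ on $\Omega$. Only finitely many of the singular hyperplanes of \eqref{gamma} meet the tube $|\re\nu|\le s+1$, and none passes through $\nu_0$. By Stirling's formula, there is a $b_2\in\cO$ with $b_2(\nu_0)\ne0$ such that $b_2/c$ is holomorphic and polynomially bounded on that tube. For $\Phi\in\cH$, the product $(b_2/c)\Phi$ is a limit of elements of $\cH$ in the seminorm $p_{s,l}$, as one sees by cutting off its inverse Laplace transform. We may therefore define
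\[
\cG\Phi=\cG_1S\big((b_2/c)\Phi\big),\qquad b=b_1b_2 .
\]
Then $\cG$ is continuous, and $\cF\cG\Phi=b\Phi$ on $\Omega$, hence on the whole tube where the left side is defined. Finally $\cF(\cG\cF f-bf)=0$, so $\cG\cF f=bf$ by Lemma \ref{inj}.
\end{proof}

\begin{corollary}\label{base}
If $\nu_0$ is very dominant, the map $\cB(\sigma\otimes\cO)\to\Hom_{(\g,K)}(\cY,\cA)$ given by $\psi\mapsto(\cP\psi)\circ\iota$ is bijective after localization at $\nu_0$.
\end{corollary}

\begin{proof}
By \eqref{transpose}, the map is the transpose $\cH'\to\cT'$ of $\cF$. Any $u\in\cT'$ extends to $\cT_{r,m}$ for large $r$ and $m$, and then $bu=(u\circ\cG)\circ\cF$. This proves surjectivity.

Suppose $\psi\circ\cF=0$. The functional $\psi$ is bounded by some $p_{s,l}$. Choose $r$ and $m$ large enough for \eqref{Fbound}. For $\Phi\in\cH$, approximate $\cG\Phi$ in $\cT_{r,m}$ by elements $f_i\in\cT$. Then $p_{s,l}(\cF f_i-b\Phi)\to0$, so $\psi(b\Phi)=0$. Hence $b\psi=0$, which proves injectivity.
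\end{proof}

\section{Vanishing Theorem}

In 5.1, we extend Corollary \ref{base} to all families of principal series and all parameters. In 5.2, we prove Theorem 1(1) and Theorem 2.

\subsection{}
\begin{defn}
Let $E$ be a $P$ module with a commuting action of $\cO$. We say that $E$ is \emph{good} at $\nu_0$ if $I(E)$ is finite at $\nu_0$, $\cE^i_{\nu_0}(I(E))=0$ for $i>0$, and $\cP$ induces a bijection $\cB(E)_{\nu_0}\to\cE^0_{\nu_0}(I(E))$.
\end{defn}

Finite direct sums and direct summands of good modules are good.

\begin{lemma}\label{good}
\begin{enumerate}
\item If $E$ is good at $\nu_0$ and $F$ is a finite dimensional $G$ module, then $F\otimes E$ is good at $\nu_0$.
\item If $\cdots\to C_1\to C_0\to E\to0$ is an $\cO$ linear exact sequence of $P$ modules and every $C_j$ is good at $\nu_0$, then $E$ is good at $\nu_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $I(F\otimes E)\cong F\otimes I(E)$, and $F\otimes X'$ is a lattice if $X'$ is. Moving $F$ to the second argument of $\Ext$ and of $\Hom$ replaces $\cS'(G)$ by $F^*\otimes\cS'(G)$, compatibly with $\cP$. The matrix coefficients of $F$ are multipliers of $\cS'(G)$. So the map $f(g)\mapsto g\cdot f(g)$ identifies $F^*\otimes\cS'(G)$, as a $G$ module, with a direct sum of $\dim F$ copies of $\cS'(G)$.

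(2) $I(E)$ is a quotient of $I(C_0)$, so it is finite at $\nu_0$. The complex $I(C_\bullet)$ is a resolution of $I(E)$ by modules that are acyclic for $\cE^\bullet_{\nu_0}$. Hence $\cE^i_{\nu_0}(I(E))$ is the $i$th cohomology of $\cE^0_{\nu_0}(I(C_\bullet))\cong\cB(C_\bullet)_{\nu_0}$. By Lemma \ref{Bexact}, this is $\cB(E)_{\nu_0}$ for $i=0$ and zero otherwise.
\end{proof}

\begin{theorem}\label{allgood}
Let $\delta$ be an irreducible $M$ module and let $Q$ be a finitely generated $\cO$ module. Then $\delta\otimes Q$ is good at every $\nu_0\in\fa^*$.
\end{theorem}

\begin{proof}
By Theorem \ref{wallach}, there is a small $K$ type $\tau$ on which $\Gamma$ acts by the same character as on $\delta$. Let $\sigma=\tau|_M$. As $\cY$ is projective, Lemma \ref{cyclic} and Corollary \ref{base} show that $\sigma\otimes\cO$ is good at every very dominant point.

Let $P_\C\subset G_\C$ be the parabolic subgroup with Lie algebra $\fq$. Its character $\C_{4\rho}=(\det\fn)^{2}$ is trivial on $M$. Tensoring $\cO$ with a character of $A$ amounts to a translation of the variable. So, for a given $\nu_0$, the module $\sigma\otimes\C_{4j\rho}\otimes\cO$ is good at $\nu_0$ for all large $j$. By Lemma \ref{good}(1), the same holds after tensoring with any finite dimensional $G_\C$ module $F$.

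Let $E_1$ be a finite dimensional algebraic $P_\C$ module. The line bundle on $G_\C/P_\C$ associated with $\C_{-4\rho}$ is ample. By Serre's theorem, the bundle associated with $E_1\otimes\C_{-4j\rho}$ is generated by its space $F$ of global sections for all large $j$. This gives a surjection $F\otimes\C_{4j\rho}\to E_1$ of $P_\C$ modules. Repeating the argument with the kernel, we obtain a left resolution of $E_1$ by such modules, with every $j$ as large as we please. By Lemma \ref{good}(2), $\sigma\otimes E_1\otimes\cO$ is good at every $\nu_0$.

The representation $\delta\otimes\sigma^*$ factors through $M/\Gamma$, which is a compact subgroup of a Levi factor of $P_\C$. So it has a constituent in common with some irreducible algebraic module $E_1$ of that Levi factor, and $A$ acts on $E_1$ by a character. Then $\delta$ is a direct summand of $\sigma\otimes E_1$ as an $M$ module. After a translation of the variable, $\delta\otimes\cO$ is a direct summand of $\sigma\otimes E_1\otimes\cO$. Hence it is good at every point. Finally, apply Lemma \ref{good}(2) to a free resolution of $Q$.
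\end{proof}

\begin{corollary}\label{center}
Let $E$ be a $P$ module on which $\fn$ acts trivially, and let $\chi$ be a maximal ideal of $Z(\g)$. Then $I(E)$ is finite at $\chi$ and $\cE^i_\chi(I(E))=0$ for $i>0$. The image of $\cP$ generates $\cE^0_\chi(I(E))$ over $Z(\g)_\chi$.
\end{corollary}

\begin{proof}
We may assume $E=\delta\otimes Q$. The center acts on $I(E)$ through the Harish-Chandra homomorphism $Z(\g)\to\cO$ attached to $\delta$, which is finite. So there are finitely many points $\nu_0$ over $\chi$, and an $\cO$ module vanishes at $\chi$ if it vanishes at each of them. Let $X'$ be a sum of lattices of $I(E)$, one at each of these points. Apply Theorem \ref{allgood} to the $\cO$ modules $I(E)/X'$, $\Ext^i(X',\cA)$, and the cokernel of $\cB(E)\to\Hom(X',\cA)$.
\end{proof}

\subsection{}
We can now prove the first two main results.

\begin{proof}[Proof (of Theorem 1(1))]
It suffices to show that $\cE^i_\chi(V)=0$ for all maximal ideals $\chi$ of $Z(\g)$, all finitely generated $V$ and all $i>0$. This holds for $i>\dim\fp$. We argue by descending induction. Let $i>0$ and assume that $\cE^{i+1}_\chi$ vanishes on finitely generated modules, hence on all modules finite at $\chi$. By Lemma \ref{filtration}, we may assume that $V$ embeds in $X=I(V/\fn V)$. By Corollary \ref{center}, $X$ is finite at $\chi$, and both ends of the exact sequence
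\[
\cE^i_\chi(X)\to\cE^i_\chi(V)\to\cE^{i+1}_\chi(X/V)
\]
are zero.
\end{proof}

\begin{proof}[Proof (of Theorem 2)]
The integral in the Theorem is the composition of $\cP\psi$ with the natural map $V\to I(V/\fn^jV)$, which proves the converse statement. Let $\mathrm{Po}(V)\subset\Hom_{(\g,K)}(V,\cA)$ be the space of all these integrals, for all $j$. It is a $Z(\g)$ submodule, since $Z(\g)$ acts on $\cS'(G)$ and commutes with $R$. It therefore suffices to show that, for each $u$ and each maximal ideal $\chi$, there is a $z\notin\chi$ with $zu\in\mathrm{Po}(V)$.

We use induction on the length of the filtration in Lemma \ref{filtration}. Let $U\subset V$ be its first term. By Theorem 1(1), $u|_U$ extends to a lattice of $I(U/\fn U)$ at $\chi$ that contains $U$. By Corollary \ref{center}, there is a $z\notin\chi$ such that $zu|_U$ is the Poisson integral of some $\psi\in\cB(U/\fn U)$.

The module $V$ is finitely generated over $U(\fn)\otimes Z(\g)$ [RRG I, 3.7]. The ideal of this algebra generated by $\fn$ has the Artin--Rees property [McC]. Hence $U\cap\fn^jV\subset\fn U$ for some $j$. Regard $\psi$ as an element of $\cB(U/(U\cap\fn^jV))$. By Lemma \ref{Bexact}, it extends to an element of $\cB(V/\fn^jV)$. The Poisson integral $u'$ of the extension agrees with $zu$ on $U$. So $zu-u'$ factors through $V/U$, and by induction $z'(zu-u')\in\mathrm{Po}(V/U)\subset\mathrm{Po}(V)$ for some $z'\notin\chi$.
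\end{proof}

\section{Applications}

In 6.1, we derive the solvability of invariant systems. In 6.2, we prove Theorem 3. In 6.3, we treat smooth sections of arbitrary growth in real rank one.

\subsection{}
\begin{proof}[Proof (of Theorem 1(2))]
The sequence \eqref{pres} begins a projective resolution of $V$. So the tempered sections $h$ with $D_1h=0$, modulo those of the form $Df$, form the space $\Ext^1_{(\g,K)}(V,\cA)$. This is zero by Theorem 1(1).

Suppose that $h$ is smooth of moderate growth with exponent $r$. The sections with this exponent that are killed by $D_1$ form a smooth Fr\'echet representation of $G$ under $L$. By the theorem of Dixmier and Malliavin [DM], $h$ is a finite sum $\sum L(\varphi_i)h_i$, with $\varphi_i\in C_c^\infty(G)$ and $h_i$ in that representation. Choose tempered sections $f_i$ with $Df_i=h_i$. Then $f=\sum L(\varphi_i)f_i$ solves $Df=h$. It is smooth of moderate growth, since left derivatives of $f$ fall on the $\varphi_i$.
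\end{proof}

\begin{corollary}
An invariant differential operator $D$ is surjective on tempered sections if and only if no nonzero invariant operator $D'$ satisfies $D'D=0$.
\end{corollary}

\begin{proof}
The second condition says that $D_1=0$.
\end{proof}

\subsection{}
\begin{proof}[Proof (of Theorem 3)]
Let $Y_\bullet\to V$ be a resolution by modules $Y(E_j)$. The complex $Y_\bullet^\infty$ of Fr\'echet spaces has dual $\Hom_{(\g,K)}(Y_\bullet,\cA)$, which is exact in positive degrees by Theorem 1(1). Thus the range of each transposed differential is a kernel, and so it is weak$^*$ closed. By the closed range theorem, every differential of $Y_\bullet^\infty$ has closed range. By the Hahn--Banach theorem, $Y^\infty_\bullet$ is exact in positive degrees.

Hence $V^\infty$ is a Hausdorff quotient of $Y(E_0)^\infty$, and the higher derived functors of $V\mapsto V^\infty$ vanish. So the functor is exact. The range of a morphism is the kernel of the map to its cokernel, and is therefore closed.

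The dual of $V^\infty$ is $\Hom_{(\g,K)}(V,\cA)$. Let $V$ have finite length. A left $K$ finite element of this dual takes values in analytic functions, by ellipticity, and is determined by evaluation at $e$. Matrix coefficients have moderate growth, so every $K$ finite functional on $V$ arises in this way. Thus $V^\infty$ is a smooth Fr\'echet globalization of $V$ of moderate growth. By uniqueness ([Cas], 11.6.7 of [RRG II]) it is the Casselman--Wallach globalization. Finally, a nonzero finitely generated module has an irreducible quotient, so $V^\infty\neq0$ if $V\neq0$. An exact functor with this property is faithful.
\end{proof}

\subsection{}
Let $G$ be linear, and let $\cA_0$ be the module of right $K$ finite smooth functions on $G$. We use the theorem of Kashiwara and Schmid ([KS], [Kas]) that $\Ext^i_{(\g,K)}(V,\cA_0)=0$ for $i>0$ if $V$ has finite length.

\begin{proof}[Proof (of Theorem 4)]
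We show that $\Ext^1(V,\cA_0)=0$ for every finitely generated $V$. Let $B\subset Z(\g)$ be the polynomial ring in the Casimir element, and let $B'$ be its field of fractions. In real rank one, $S(\fp)^K$ is generated by the symbol of the Casimir element. So each $K$ isotypic component of $V$ is finitely generated over $B$. The $B$ torsion submodule of $V$ is therefore admissible and finitely generated, hence of finite length. We may thus assume that $V$ is torsion free. For nonzero $b\in B$, the module $V/bV$ has finite length, so $\Ext^1(V/bV,\cA_0)=0$. Hence $b$ acts injectively on $\Ext^1(V,\cA_0)$. It remains to find one such $b$ that acts by zero.

After adding a projective summand to $V$, we may assume that $V$ is the cokernel of an endomorphism $d$ of some $Y(E)$. The algebra $\Lambda=\End_{(\g,K)}(Y(E))$ is finitely generated and torsion free as a $B$ module. It acts faithfully on the compactly supported sections of $G\times_KE$ and is stable under formal adjoints. Consequently a self adjoint nilpotent element is zero, and $a^*a=0$ implies $a=0$. So $\Lambda$ has no nonzero nilpotent ideal, and $\Lambda\otimes_BB'$ is semisimple. Thus $dxd=bd$ for some $x\in\Lambda$ and some nonzero $b\in B$.

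The endomorphism $b-dx$ kills the image of $d$. It induces a map $V\to Y(E)$ whose composition with the projection onto $V$ is multiplication by $b$. As $Y(E)$ is projective, $b$ acts by zero on $\Ext^1(V,\cA_0)$.
\end{proof}

\end{document}
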